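\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sh}{\mathsf h}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blow-up for the energy-supercritical HNLW]{Finite-time blow-up for the defocusing energy-supercritical Hartree nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

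\begin{abstract}
We study the real-valued defocusing Hartree nonlinear wave equation (HNLW) on $\R^d$ with potential $|x|^{-\gamma}$. At the energy-critical exponent $\gamma=4$, it is known to be globally well-posed, with or without stochastic forcing. We show that this exponent is sharp in dimensions $d\ge8$. For every $\gamma>4$ and every $d>\gamma+3$, there are smooth compactly supported data whose solution blows up in finite time, and all but an arbitrarily small fraction of the energy collapses to a point.

The solution passes its energy along an infinite sequence of thin rings. The proof combines a reduction to a chain of oscillators, an explicit homoclinic orbit of the Garnier system, symbolic dynamics, and a fixed point argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hartree nonlinear wave equation}
This paper concerns the Cauchy problem
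\begin{equation}\label{HNLW}
\begin{cases}
\partial_t^2u-\Delta u+(|\cdot|^{-\gamma}*u^2)u=0\\
(u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{cases}
\qquad (t,x)\in\R_+\times\R^d,
\end{equation}
for real-valued $u$ and $0<\gamma<d$. The conserved energy is
\[
E[u]=\int_{\R^d}\mathcal E(t,x)\,dx,\qquad
\mathcal E=\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac14(|\cdot|^{-\gamma}*u^2)u^2 .
\]
The scaling-critical regularity is $s_c=\frac\gamma2-1$. Thus \eqref{HNLW} is energy-critical for $\gamma=4$ and energy-supercritical for $\gamma>4$. We write $\mathcal H^s=H^s\times H^{s-1}$.

The study of \eqref{HNLW} goes back to Menzala and Strauss \cite{MS82}. For $\gamma=4$, Miao, Zhang, and Zheng \cite{MZZ14} proved that all finite energy solutions are global and scatter. Li, Tao, and Zhao \cite{LTZ23} used that theorem, together with the perturbative method of \cite{P17,OP16}, to obtain global solutions in the presence of additive noise and rough random data. These results leave open whether the repulsive sign of the interaction keeps solutions regular when $\gamma>4$.

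For local nonlinearities, defocusing blow-up is now known in several cases. Tao \cite{T16a} obtained it for specially designed systems, and Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS22} for the Schr\"odinger equation. Shao, Wei, and Zhang \cite{SWZ25} and Buckmaster and Chen \cite{BC24} treated complex-valued waves by means of imploding relativistic fluids. Real-valued waves with a power nonlinearity were treated very recently in \cite{CIP26,SWZ26}. In particular, Cadiot, Ionescu, and Palasek \cite{CIP26} gave a computer-assisted construction of discretely self-similar solutions of the cubic equation in dimensions $d\ge9$. We are not aware of an earlier blow-up result for \eqref{HNLW}.

\subsection{Main result}
We show that global regularity fails immediately above the energy-critical exponent.

\begin{theorem}\label{THM}
Let $\gamma>4$, $d>\gamma+3$, and $\kappa>0$. There exist real-valued $u_0,u_1\in C_c^\infty(\R^d)$ and $0<T<\infty$ such that the solution of \eqref{HNLW} is smooth on $[0,T)\times\R^d$ and
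\begin{equation}\label{blow}
\lim_{t\uparrow T}\|(u,\partial_tu)(t)\|_{\mathcal H^s}=\infty\qquad\text{for every }s>1.
\end{equation}
Moreover, for every $r>0$,
\begin{equation}\label{conc}
\limsup_{t\uparrow T}\int_{|x|>r}\mathcal E(t,x)\,dx\le\kappa E[u].
\end{equation}
\end{theorem}

The energy concentrates at the scale $(T-t)^{4/\gamma+o(1)}$, which is much wider than the backward light cone. This is possible because the Hartree term transfers energy at a distance.

Let us outline the proof. The solution is a sum of standing waves supported near thin coaxial rings. The $n$th \emph{generation} consists of two rings of radius about $K^{-4n/\gamma}$ carrying the frequency $K^n$, where $K>1$. Since $\gamma>4$, a ring can be thin and still contain exponentially many wavelengths. Each ring then behaves like one anharmonic oscillator, and \eqref{HNLW} reduces to a weakly coupled chain of pairs of oscillators.

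Each pair has a Smale horseshoe. By prescribing its itinerary, we make the $n$th pair do three things in turn:
\begin{itemize}
\item[(i)] it drains almost all of the remaining energy from generation $n-1$;
\item[(ii)] it amplifies generation $n+1$, by parametric resonance, from a size small enough to be present in $C^\infty$ data;
\item[(iii)] it gives half of its energy to generation $n+1$, which then takes over.
\end{itemize}
This takes a time of order $K^{-n}e^{\sqrt n}$, which is summable. The construction is topological, and so it tolerates the errors made in the reduction.

\begin{remark}
Several ideas come from earlier work. A self-replicating transfer of energy was used by Tao \cite{T16b} for an averaged Navier--Stokes equation. Following a chain of periodic orbits to high frequencies is the strategy of \cite{CKSTT10}. For Kirchhoff equations, Ghisi and Gobbino \cite{GG23} showed that a heteroclinic connection between simple modes, if it exists, gives blow-up with an external force. The use of a horseshoe to steer an action variable belongs to the theory of Arnold diffusion \cite{A64}, and Lemma~\ref{LEM:loc} is modelled on Gelfreich--Turaev \cite{GT17}. Integrable nonlocal wave equations of Garnier type were studied in \cite{CHW93}.
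\end{remark}

\begin{remark}
We use $d>\gamma+3$ to make the potential of a ring $C^1$. The range $d-3\le\gamma<d$, and in particular $d=5,6,7$, is not covered. Theorem \ref{THM} shows that the deterministic input of \cite{LTZ23} has no supercritical analogue. Our data are very special, however, and we make no claim about almost sure well-posedness for $\gamma>4$.
\end{remark}

Section \ref{SEC:2} introduces the chain and analyzes one pair. Section \ref{SEC:3} studies its effect on neighbouring generations. Section \ref{SEC:4} constructs a cascade for the chain, and Section \ref{SEC:5} deduces Theorem \ref{THM}.

\section{Preliminaries}\label{SEC:2}

\subsection{Notation and standard facts}
The parameters are chosen in this order: $\eps$ small, $b$ small, $N$ large, $\lambda$ small together with $(E_*,k,K)$, and $n_0$ large. Constants never depend on $n_0$ or $n$.

We use the Poincar\'e--Melnikov and isoenergetic KAM theorems \cite{AKN06}, the Hadamard--Perron theorem \cite{KH95}, and the following two elementary facts.

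\smallskip\noindent
(F1) If $M\in SL_2(\R)$ is within $\eta$ of the rotation by $\alpha$ and $\dist(\alpha,\pi\Z)\ge\eta'\gg\eta$, then $M$ is elliptic and $\|M^J\|\le1+C\eta/\eta'$ for all $J\in\Z$.

\smallskip\noindent
(F2) Let $y''+Qy=0$ and $\cR>0$, and put $\cJ=Q\cR^2+\frac12\cR\cR''-\frac14\cR'^2$. Then
\[
\cJ'=\tfrac12\cR(\cR'''+4Q\cR'+2Q'\cR),
\]
and $\tilde y=y/\sqrt\cR$ solves $(\cR\partial_t)^2\tilde y+\cJ\tilde y=0$. Suppose that $\cJ>0$ and $\int|\cJ'|/\cJ\le1$. Then, in the coordinates $(\cJ^{1/4}\tilde y,\cJ^{-1/4}\cR\tilde y')$, the propagator is within $C\int|\cJ'|/\cJ$ of the rotation by $\int\sqrt\cJ/\cR$.

\subsection{Rings and the oscillator chain}
Write $x=(x',z)\in\R^{d-1}\times\R$ and $r=|x'|$. A point $P=(r,z)$ with $r>0$ represents a $(d-2)$-sphere, which we call a ring. The mean of $|x-\tilde x|^{-\gamma}$ over two rings is
\begin{equation}\label{ker}
\cG(P,P')=c_d\int_0^\pi\Big(|P-P'|^2+4rr'\sin^2\frac\vartheta2\Big)^{-\gamma/2}\sin^{d-3}\vartheta\,d\vartheta .
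\end{equation}
Since $\gamma<d-3$, this function is $C^1$. Let $g_0=\cG((1,0),(1,0))$. By symmetry and homogeneity, $\partial_r\cG=-\gamma g_0/2$ at that point. Hence, for small $b>0$ and $r_2=(1+b)^{-1/\gamma}$, there is $z_2>0$ with $\cG((1,0),(r_2,z_2))=g_0$.

For $n\ge n_0$, we use the rings
\[
P_{n,1}=R_n(1,D),\qquad P_{n,2}=R_n(r_2,D+z_2),\qquad R_n=K^{-4n/\gamma},\quad D=\lambda^{-1/\gamma}.
\]
Put $\Lambda^{n,j}_{n',j'}=g_0^{-1}K^{-2n-2n'}\cG(P_{n,j},P_{n',j'})$. For $n=n'$ this equals $1$, except that $\Lambda^{n,2}_{n,2}=1+b$. For $|n-n'|=i\ge1$, it equals $\lambda c_i(1+o(1))$ as $\lambda\to0$, where
\[
c_i=g_0^{-1}K^{-2i}(1-K^{-4i/\gamma})^{-\gamma}\lesssim K^{-2i}.
\]
With $k_1=1$ and $k_2=k$, the \emph{chain} is the system
\begin{equation}\label{chain}
K^{-2n}\ddot y_{n,j}+(k_j^2+Q_{n,j})y_{n,j}=0,\qquad Q_{n,j}=\sum_{n',j'}\Lambda^{n,j}_{n',j'}y_{n',j'}^2+e_{n,j}(t).
\end{equation}
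We call $y_{n,1}$ the \emph{main} oscillator and $y_{n,2}$ the \emph{auxiliary} oscillator. The $e_{n,j}$ are errors, and the chain is Hamiltonian when they vanish.

To control the spatial harmonics generated by \eqref{HNLW}, we also need the equations
\begin{equation}\label{hill}
K^{-2n}\ddot y+(l^2k_j^2+Q_{n,j})y=0,\qquad l=1,3,5,\dots
\end{equation}
We denote their propagators by $U_{n,j,l}(t,t')$ and measure them in the norm $|y|_l^2=l^2k_j^2y^2+K^{-2n}\dot y^2$. Set
\[
L_n=\sqrt n,\qquad h_n=K^{-n(\frac12-\frac2\gamma)},\qquad t_n^\circ=-K^{-n}e^{n^{3/4}}.
\]

\begin{definition}\label{DEF}
A \emph{cascade} consists of times $t_n^*\uparrow0$ with $t_{n+1}^*-t_n^*\sim K^{-n}e^{L_n}$ and a solution of \eqref{chain} on $[t_{n_0}^*,0)$ with the properties below. Generation $n$ is present only for $t\ge t_n^\circ$, and is set to zero earlier. We call $[t_n^*,t_{n+1}^*]$ \emph{stage $n$}.
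\begin{itemize}
\item[(C1)] Always $|y_{n,j}|_1\le C$. During stage $n$, $|y_{n,1}|_1+|y_{n,2}|_1\ge c$. For $t\ge t_{n+2}^*$, $|y_{n,j}|_1\le e^{-L_n}$.
\item[(C2)] There are nondecreasing functions $0<\varrho_{n,j}\le1$, with $\varrho_{n,j}\le\exp(-ce^{L_n})$ for $t\le t_{n-1}^*$, such that, for all odd $l$ and $t'\le t$,
\[
|y_{n,j}(t)|_1\le e^{CL_n}\varrho_{n,j}(t),\qquad \|U_{n,j,l}(t,t')\|\le e^{CL_n}\frac{\varrho_{n,j}(t)}{\varrho_{n,j}(t')}.
\]
\end{itemize}
\end{definition}

The next statement says that cascades exist even when the errors depend on the cascade itself. Its proof occupies the paper until the end of Section \ref{SEC:4}.

\begin{proposition}\label{PROP}
The parameters can be chosen so that the following holds for all large $n_0$. Let $\cZ$ be a compact, convex, metrizable subset of a locally convex space. Let $Z\mapsto e_{n,j}(Z)$ be continuous from $\cZ$ to $L^\infty$ with the weak-$*$ topology, and assume $|e_{n,j}|\le h_n^{1/3}$. Let $\mathcal F(Z,y)\in\cZ$ be defined whenever $y$ is a cascade for $e(Z)$, and be continuous in $Z$, in the times $t_n^*$, and in $y$ for locally uniform convergence. Then $\mathcal F(Z,y)=Z$ for some such pair.
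\end{proposition}

\subsection{A single pair}
In its own time $K^nt$, an isolated generation has the Hamiltonian
\[
H_b=\tfrac12\big(|\dot y|^2+y_1^2+k^2y_2^2\big)+\tfrac14q^2+\tfrac b4y_2^4,\qquad q=y_1^2+y_2^2.
\]
We consider energies $E\in[\eps/4,2\eps]$ and $k^2-1\in[\eps/10,\eps/5]$. The \emph{simple mode} is $(Y,0)$, where $\ddot Y+Y+Y^3=0$. It has amplitude $A$, with $A^2=2E+O(\eps^2)$, and period $T_0=2\pi/\omega$, with $\omega=1+\frac34E+O(\eps^2)$. Let $\bar q$ be the mean of $Y^2$.

\begin{lemma}\label{LEM:pair}
For small $\eps$ and then small $b>0$, the simple mode is hyperbolic and has a transverse homoclinic orbit, analytic in $(E,k)$. Along this orbit, $\int(y_2^2+\dot y_2^2)\,dt$ is bounded independently of $b$, and $q=q_h(t)$ is asymptotic to $Y^2(t)$ at $-\infty$ and to $Y^2(t-\sigma)$ at $+\infty$. Moreover:
\begin{itemize}
\item[(i)] $\sigma/T_0$ is nonconstant in each of the variables $E$ and $k$;
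\item[(ii)] the function $\mathcal D(t)=q_h(t-T_0)-q_h(t)$ satisfies $\widehat{\mathcal D}(\xi)\neq0$ for $|\xi-2|\le10\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By first-order averaging, $\psi''+(k^2+Y^2)\psi=0$ has a Floquet solution
\[
\psi_0=e^{\mu t}\big(\cos(\omega t+\alpha_0)+O(\eps)\big),\qquad \cos2\alpha_0=1-\frac{4(k^2-1)}{A^2},\qquad \mu=\frac{A^2}8\sin2\alpha_0+O(\eps^2).
\]
Here $\mu\sim\eps$, which gives hyperbolicity.

\smallskip\noindent
\textbf{Step 1: the case $b=0$.} We use double commutation \cite{GT96}. For $s\in\R$, set
\[
\psi=e^{-s/2}\psi_0,\qquad \tau=1+\int_{-\infty}^t\psi^2,\qquad S=\int_{-\infty}^t\psi Y=\frac{\psi Y'-\psi'Y}{k^2-1}.
\]
Differentiation shows that $Y-\psi S/\tau$ and $\psi/\tau$ solve $y''+(k_j^2+q_s)y=0$ for $j=1$ and $j=2$, respectively, where $q_s=Y^2+2(\log\tau)''$. It also shows that $2YS+4\psi'$ solves the same equation as $\psi$. This function decays at $-\infty$, so it equals $c_0\psi$ for a constant $c_0$ independent of $s$. Multiplying by $\psi$ and integrating, we get $S^2+2\psi^2=c_0(\tau-1)$. In particular, $c_0>0$. The last two identities imply that
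\[
y_1=Y-\psi S/\tau,\qquad y_2=\sqrt{c_0}\,\psi/\tau
\]
satisfy $y_1^2+y_2^2=q_s$. This is a family of homoclinic orbits of $H_0$. As $t\to\infty$, $y_1$ approaches $-A(\cos(\omega t+2\alpha_0)+O(\eps))$, which gives (i) for $b=0$.

Let $\Theta(t)=\log\int_{-\infty}^t\psi_0^2$ and $\varsigma(x)=e^x/(1+e^x)$. Then
\begin{equation}\label{Theta}
\Theta'=2\mu\big(1+\cos\vartheta+O(\eps)\big),\qquad\vartheta=2\omega t+2\alpha_0.
\end{equation}
We have $\partial_sq_s=-2(\Theta'\varsigma'(\Theta-s))'$. By \eqref{Theta}, its Fourier transform at $\xi=2\omega+2\mu\nu$, with $\nu$ bounded, has modulus $2\pi\nu/\sinh(\pi\nu)+O(\eps)$. This transform changes by $O(\eps)$ when $s$ does. Since $\mathcal D=q_{s+2\mu T_0}-q_s$, we obtain (ii) for $b=0$.

\smallskip\noindent
\textbf{Step 2: splitting.} Write $\Theta'=F(\Theta)$, where $F\ge0$ is periodic with frequency $\omega/\mu$. The Melnikov potential is
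\[
\frac14\int y_2^4\,dt=\frac{c_0^2}4\int F(\Theta)\,\varsigma'(\Theta-s)^2\,d\Theta .
\]
All Fourier coefficients of $F$ are $O(\mu)$. By \eqref{Theta} and an integration by parts, the first one has modulus
\[
\frac\mu\pi\Big|\int_{-\pi}^\pi(1+\cos\vartheta)^2e^{i(\vartheta+\sin\vartheta)}d\vartheta\Big|+O(\eps\mu)
=\frac\mu\pi\int_{-\pi}^\pi\sin\vartheta\,\sin(\vartheta+\sin\vartheta)\,d\vartheta+O(\eps\mu).
\]
The last integrand is positive almost everywhere. The Fourier transform of $\varsigma'^2$ is $\pi\nu(1+\nu^2)/(6\sinh\pi\nu)$, and $\omega/\mu\to\infty$ as $\eps\to0$. Hence the first harmonic of the Melnikov potential dominates all higher ones in $C^2$.

The potential therefore has a nondegenerate critical point depending smoothly on $(E,k)$. For small $b$, such a point continues to a transverse homoclinic orbit. This orbit converges to the unperturbed one as $b\to0$, with uniform exponential decay, so the other assertions persist.
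\end{proof}

We write $\mathfrak s(\xi)=\widehat{\mathcal D}(\xi)/(e^{-i\xi T_0}-1)$. This is the Abel-regularized Fourier transform of $q_h-\bar q$. It is regular away from $2\omega\Z\setminus\{0\}$, and in particular bounded on $[0,2]$.

On the section $\{y_1=0,\ \dot y_1>0\}$, let $(s,v)$ be the stable and unstable eigencoordinates of the simple mode. They are linear functions of $(y_2,\dot y_2)$. A transverse homoclinic orbit gives a horseshoe with two symbols in a small box $|s|,|v|\le\delta_0$ \cite{Sh67}. The symbol $\sa$ is one turn along the simple mode. The symbol $\sh$ is one homoclinic excursion, padded by a fixed large number of turns, which we include in $\sigma$. Each of the two return maps $(s,v)\mapsto(\bar s,\bar v)$ can be written as
\begin{equation}\label{cross}
\bar s=\mathsf f(s,\bar v,E),\qquad v=\mathsf g(s,\bar v,E),
\end{equation}
where $(\mathsf f,\mathsf g)$ is smooth and is a contraction of the box into its interior in the maximum norm. Every bi-infinite word is thus followed by a unique orbit of each energy. We call its successive points on the section \emph{nodes}.

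\section{Energy transfer between generations}\label{SEC:3}

In this section, time is the own time of one generation, which follows the horseshoe.

\subsection{Words that transfer energy}
Couple the pair to the main oscillator $\zeta$ of the next generation (side $+$) or of the previous one (side $-$):
\begin{equation}\label{model}
H_b+I+\tfrac12(\Lambda_1y_1^2+\Lambda_2y_2^2)\zeta^2=E_*,\qquad I=\tfrac12(K^{\mp2}\dot\zeta^2+\zeta^2)+\tfrac14\zeta^4 .
\end{equation}
Here $\Lambda_j=\lambda(c_1+o(1))$. \emph{On side $-$, we reverse time throughout this section.} The aim on both sides is then to increase $I$.

Let $\phi$ and $\Omega(I)$ be the angle variable and frequency of $\zeta$. The function $g(I,\phi)=-\zeta\dot\zeta/I$ is smooth up to $I=0$. It has mean zero in $\phi$, and its second Fourier coefficient is nonzero. Along any fixed finite word, $\log I$ changes by
\begin{equation}\label{gain}
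\lambda\big(c_1G+o(1)\big),\qquad G=\int q(t)\,g(I,\phi+\Omega(I)t)\,dt,
\end{equation}
where the \emph{gain} $G$ is computed along the uncoupled ($\lambda=0$) orbit.

Let $\Gamma$ be an uncoupled orbit whose symbols are all $\sa$ from node $0$ on. For a finite word $w$, let $\Gamma^w$ be the uncoupled orbit obtained by inserting $w$ at node $0$, with nodes asymptotic to those of $\Gamma$ in the past. Integrals over $w$ below are taken along $\Gamma^w$.

\begin{lemma}\label{LEM:words}
Given $G_0,\delta>0$, there are a nonempty open set $\mathcal P$ of parameters $(E_*,k,K)$ and a finite list of words with the following properties. On $\mathcal P$, we have $|E_*-\eps|+|K-1-\eps|<\eps^2$ and $\partial_E(\sigma/T_0)\ne0$ at $E=E_*$. Moreover:
\begin{itemize}
\item[(i)] For each $\Gamma$ with $0\le I\le0.7E_*$, some word in the list has gain $G\ge G_0$.
\item[(ii)] On side $-$ with $I=0$, the word can be chosen so that, in addition,
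\[
\Big|\int_w(q-\bar q)\exp(-2iK^{-m}t)\,dt\Big|\le\delta K^{2m}G\qquad\text{for all }m\ge2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Choose $E_*$ so that $\partial_E(\sigma/T_0)$ does not vanish identically in $k$. Then choose $K$ transcendental over $\mathbb Q(T_0(E_*)/\pi)$. Put $\alpha=\Omega T_0$ and $\beta=\Omega\sigma$, evaluated with the pair at energy $E_*-I$. The function $\alpha$ is strictly increasing in $I$ and independent of $k$. By Lemma \ref{LEM:pair}\,(i), after excluding countably many $k$, we have $\partial_E(\sigma/T_0)\neq0$, and $\alpha/2\pi$ and $\beta/2\pi$ are never both rational. By compactness, it suffices to find, for these parameters and each $\Gamma$, a word satisfying strict inequalities.

(i) Define
\begin{align*}
G_\sa(\phi)&=\int_0^{T_0}Y^2(t)g(I,\phi+\Omega t)\,dt,\\
G_\sh(\phi)&=\int_\R\big(q_h(t)-Y^2(t)\mathbf 1_{t<0}-Y^2(t-\sigma)\mathbf 1_{t>\sigma}\big)g(I,\phi+\Omega t)\,dt .
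\end{align*}
Both have mean zero. The \emph{formal gain} of a word is the sum of these functions over its letters, with $\phi$ advanced by $\alpha$ after each $\sa$ and by $\beta$ after each $\sh$. If the number of excursions is fixed and they are separated by long runs of $\sa$ of comparable lengths, then the true gain differs from the formal gain by $o(1)$. Let $\Sigma_m$ be the formal gain of $\sa^m$.

Suppose first that $m\alpha\in2\pi\Z$ and $\Sigma_m\not\equiv0$ for some $m$. Then $\Sigma_m>0$ on an open set, and the multiples of $\beta$ are dense. For suitable $a$ and $j'\gg j\gg1$, the word $(\sa^{mj}\sh)^a\sa^{mj'}$ has arbitrarily large gain.

In all other cases there are $m\to\infty$ with $m\alpha\to0$ modulo $2\pi$ and $\Sigma_m\to0$ uniformly. For irrational $\alpha/2\pi$, take the denominators of its convergents and apply the Denjoy--Koksma inequality after subtracting a trigonometric polynomial. Inserting such runs between the letters realizes any formal word with arbitrarily small error. Now
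\[
G_{\sa\sh}(\phi)-G_{\sh\sa}(\phi)=\int\mathcal D(t)g(I,\phi+\Omega t)\,dt
\]
is not identically zero, by Lemma \ref{LEM:pair}\,(ii). Hence $\max(G_{\sa\sh},G_{\sh\sa})$ has positive mean. After appending a common letter if necessary, the two words advance $\phi$ by the same irrational multiple of $2\pi$. Choose the better of the two repeatedly. By unique ergodicity, the formal gain tends to infinity.

(ii) For a word with well-separated excursions at times $t_a$,
\[
\int_w(q-\bar q)e^{-i\xi t}dt=\mathfrak s(\xi)\sum_ae^{-i\xi t_a}+O(1),\qquad 0\le\xi\le2.
\]
At $I=0$, the gain is the real part of a fixed nonzero multiple of this integral at $\xi=2/K$, where $\mathfrak s\ne0$. By Kronecker's theorem, we can prescribe the phases $2K^{-m}t_a$, $1\le m\le m_0$, with arbitrary accuracy. Use a large even number $J$ of excursions. Align the phases for $m=1$ so that $G\gtrsim J$, and let them cancel in pairs for $2\le m\le m_0$. For $m>m_0$ the trivial bound $CJ$ suffices, if $m_0$ is large.
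\end{proof}

The constants $G_0$ and $\delta$ are fixed in Subsection \ref{SUB:tr}, in terms of $\eps$ and $b$ only.

\subsection{Two periodic orbits}
Let $\cO_N$ be the orbit with periodic word $\sh\sa^N$, and let $T_N$ be its period. By \eqref{cross}, for smooth $F$ the difference $\int_{\cO_N}F\,dt-N\int_0^{T_0}F|_{(Y,0)}\,dt$ converges exponentially in $C^1$ as a function of $(E,k)$. In particular, $T_N=NT_0+\sigma+O(e^{-cN})$.

Suppose that generation $n$ moves along $\cO_N$ or $\cO_{2N}$, and that all other oscillators and all errors vanish. Let $M_{i,j,l}$ be the monodromy matrix of \eqref{hill} for the oscillator $(n+i,j)$. We call $(i,j)=(1,2)$ on $\cO_N$ and $(i,j)=(1,1)$ on $\cO_{2N}$ the \emph{resonant cases}.

\begin{lemma}\label{LEM:per}
For large $N$ and then small $\lambda$, there is $(E_*,k,K)\in\mathcal P$ such that the following holds for the two orbits of energy $E_*$.
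\begin{itemize}
\item[(i)] In the resonant cases, $M_{1,j,1}$ is hyperbolic, and $\|M_{1,j,l}^J\|\le C\|M_{1,j,1}^J\|$ for all $l,J$.
\item[(ii)] In all other cases with $i\ne0$, and for $i=0$ with $l\ge3$, the matrix $M_{i,j,l}$ is elliptic, and $\|M_{i,j,l}^J\|\le1+CK^{-|i|/2}$ for all $J$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar Q_1$ and $\bar Q_2$ be the means of $Q_{n+1,1}$ on $\cO_{2N}$ and of $Q_{n+1,2}$ on $\cO_N$. For integers $a_1,a_2$, impose
\begin{equation}\label{tune}
K(1+\bar Q_1)^{1/2}\,T_{2N}=\pi a_1,\qquad K(k^2+\bar Q_2)^{1/2}\,T_N=\pi a_2 .
\end{equation}
At $\lambda=0$, this gives
\[
k=\frac{a_2}{a_1}\frac{T_{2N}}{T_N}=\frac{a_2}{a_1}\Big(2-\frac\sigma{NT_0}+O(N^{-2})\Big).
\]
Thus, for suitable $a_1,a_2$, \eqref{tune} defines a curve $(E,k(E),K(E))$ in $\mathcal P$ over an interval of energies that does not depend on $N$ or $\lambda$. Along it, $|K'|\sim1$ and $|k'|\sim1/N$.

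(i) By \eqref{tune}, the resonant frequency lies at the centre of a spectral gap. To first order in $\lambda$, the half-width of this gap is the modulus of the corresponding Fourier coefficient of the potential. This is $\lambda/N$ times a quantity comparable to $|\mathfrak s(2Kk_j)|+o_N(1)$, which is nonzero. Hence $M_{1,j,1}$ has an eigenvalue of modulus at least $1+c\lambda$, where $c=c(N)$.

By (F2) with $\cR=1$, the matrix $M_{1,j,l}$ has norm at most $1+C\lambda l^{-2}$ in a suitable frame. This settles $l\ge l_0(N)$. For $3\le l<l_0$, the distance to the centre of the nearest gap is $K^2(l^2-1)\bar Q_j$. Since the potential is nonnegative, the half-width of that gap is at most $K^2\bar Q_j+o(\lambda)$. So these matrices are elliptic.

(ii) Let $i\neq0$. By (F2) with $\cR=1$, the matrix $M_{i,j,l}$ is within $C\lambda K^{-2|i|}l^{-2}$ of a rotation. At $\lambda=0$, its angle $\alpha$ is $l\pi a_2K^{i-1}k_j/k$ on $\cO_N$ and $l\pi a_1K^{i-1}k_j$ on $\cO_{2N}$. Outside the resonant cases, we therefore have $c\le|\partial_E\log\alpha|\le C|i|$, and this persists for small $\lambda$. The set of $E$ where
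\[
\dist(\alpha,\pi\Z)\le\lambda^{1/2}K^{-3|i|/2}l^{-2}\quad\text{for some }i,j,l
\]
thus has measure $O(\lambda^{1/2})$. Outside this set we apply (F1).

Let $i=0$ and $\xi=lk_j\ge3$. We use (F2) with
\[
\cR=1-\frac{y_1^2}{2(\xi^2-1)}-\frac{y_2^2}{2(\xi^2-k^2)} .
\]
If $y''+Qy=0$, then $(y^2)'''+4Q(y^2)'+2Q'y^2=0$. It follows that $\cJ'=O(b(y_2^2+\dot y_2^2))$. Hence the monodromy is, in the frame of (F2), within $Cbl^{-2}$ of the rotation by $\alpha=\int\sqrt\cJ/\cR$, with $C$ independent of $b$ and $N$.

On the simple mode, $\sqrt\cJ/\cR$ has mean $\xi+E/(2\xi)+O(E^2/\xi)$. Since $T_0'/T_0=-\frac34+O(\eps)$, we get $|\partial_E\alpha|\sim lN$ for large $N$, with absolute constants. The proportion of energies for which $\dist(\alpha,\pi\Z)\le b^{1/2}l^{-2}$ for some $j,l$ is therefore $O(b^{1/2})$. We choose $E_*$ outside both exceptional sets and apply (F1) again.
\end{proof}

\subsection{Transfer orbits}\label{SUB:tr}
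We return to \eqref{model}. Its return maps are $O(\lambda)$ perturbations in $C^1$ of \eqref{cross}, supplemented by $\bar I=I$ and $\bar\phi=\phi+\Omega(I)\times(\text{flight time})$. We cut off the perturbation between $I=0.66E_*$ and $I=0.7E_*$.

\begin{lemma}\label{LEM:loc}
There are $\theta\in(0,1)$ and $C$, independent of small $\lambda$, with the following property. Prescribe a word, the value of $s$ at its left end and of $v$ at its right end (where these ends exist), and $(I,\phi)$ at a node $a_0$. Then there is exactly one corresponding orbit. Its node $a$ is a Lipschitz function of $(I,\phi)$, with constant $C\theta^{-|a-a_0|/2}$. Changing the symbols or the end condition beyond node $J\ge a_0$ moves node $a\le J$ by at most $C\theta^{J-a_0-|a-a_0|}$. The same holds with $(\zeta,\dot\zeta)$ in place of $(I,\phi)$.
\end{lemma}

\begin{proof}
Solve for $s$ forward, for $v$ backward, and for $(I,\phi)$ outward from $a_0$. At each node use the norm $\max(B^2|I|,B|s|,B|v|,|\phi|)$. If $B$ is large and $\lambda B^2$ is small, the equations for $(s,v)$ have Lipschitz constant $\theta_0<1$, and those for $(I,\phi)$ have Lipschitz constant arbitrarily close to $1$. Fix $\theta\in(\theta_0,1)$. The system is then a contraction for the supremum norms with weights $\theta^{|a-a_0|}$ and $\theta^{|a-a_0|/2}$, which gives the assertions. For the last one, replace $|\phi|$ by $|(\zeta,\dot\zeta)|$, written in coordinates in which the free motion of $\zeta$ is a rotation.
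\end{proof}

Call a left-infinite word \emph{amplifying} if the linearized equation for $\zeta$ along it has a solution whose sizes at the nodes satisfy $|\zeta_a|\le Ce^{-c(a'-a)}|\zeta_{a'}|$ for $a\le a'$. Here $c$ and $C$ may depend on $\lambda$. The propagators have determinant one, so this is an exponential dichotomy.

On side $+$, the periodic word of $\cO_{2N}$ is amplifying by Lemma \ref{LEM:per}.

On side $-$, concatenate words from Lemma \ref{LEM:words}\,(ii), choosing each according to the current state. By Lemma \ref{LEM:loc}, later choices change the integrals over an earlier word by at most a constant $C_0$ independent of the list. Take $G_0\gg C_0/\delta$. By \eqref{gain}, we get uniform exponential growth, and a limit of shifts gives an amplifying word.

This word has little effect on older generations. The main oscillator of generation $n-m$ has frequency $K^{-m}$ and coupling $O(\lambda K^{-2m})$. Absorb the mean of its potential into its frequency. Then, over one word of gain $G$, its propagator has norm at most $\exp(C\delta\lambda K^{-m}G)$ for $m\ge2$. Consequently, over any stretch that amplifies $\zeta$ by a factor $\mathcal A$, this norm is at most
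\begin{equation}\label{select}
(C\mathcal A^{\delta'})^{K^{-m}},\qquad\text{where we fix $\delta$ so that }\ \delta'\sum_{m\ge2} mK^{-m}\le\tfrac1{100}.
\end{equation}

On either side, consider words which agree with the amplifying word up to a large index $J_\lambda$. On side $+$, we let node $0$ be the start of a period. For a fixed word, Lemma \ref{LEM:loc} defines planar maps taking $(\zeta,\dot\zeta)$ from one node to the next. For $a\le0$, these are Lipschitz-small perturbations near the origin of a hyperbolic sequence of linear maps.

By the Hadamard--Perron theorem, for small $p_0$ and $0\le p\le p_0$, there is an orbit $\Gamma_p$ with $I=p$ at node $0$ and $I$ small in the whole past. It is unique up to the sign of $\zeta$, and continuous in $p$. A change beyond node $J$ moves its angle at node $0$ by at most $C_\lambda\theta^J$. If $J_\lambda$ is large, then such a change, with $J\ge J_\lambda$, moves node $a\in[0,J]$ by at most
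\begin{equation}\label{loc2}
C\theta^{(J-a)/2},\qquad\text{with $C$ independent of $\lambda$}.
\end{equation}

We also need the invariant subsystem $y_2=0$ of \eqref{model}. It consists of two weakly coupled oscillators whose frequency ratio is strictly monotone in $I$. It has the following properties as $\lambda\to0$.
\begin{itemize}
\item[(Q1)] Its flow is Lipschitz with constant $C_\eta e^{\eta|t|}$, where $\eta\to0$. This follows from the weighted norm used above.
\item[(Q2)] By the KAM theorem, $I$ varies by $o(1)$ along every orbit with $0.1E_*\le I\le0.65E_*$. There are uncountably many invariant tori with distinct frequency ratios in $0.45E_*<I<0.55E_*$. After discarding countably many, each is a limit of invariant tori from both sides.
\end{itemize}

\begin{proposition}\label{PROP:tr}
On each side, the amplifying word can be continued by a finite word and then by $\sa^\infty$, so that $I\le0.62E_*$ on all $\Gamma_p$, and $I\ge0.59E_*$ at all large times on some $\Gamma_p$.
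\end{proposition}

\begin{proof}
Follow $\Gamma_{p_0}$ and append words from Lemma \ref{LEM:words}\,(i). By \eqref{loc2}, the orbits before and after an insertion are close to a pair $(\Gamma,\Gamma^w)$ when $\lambda$ is small, and later insertions change the gain by at most $C_0$. So each word multiplies $I$ by at least $1+c\lambda$, until $I$ exceeds $0.61E_*$.

Let $J$ be the first node at which $I\ge0.6E_*$ for some $p\le p_0$. Replace all later symbols by $\sa$. Since $I$ changes by $O(\lambda)$ in one step, \eqref{loc2} shows that this changes $I$ by $o(1)$ up to node $J$. After node $J$, the oscillator $y_2$ decays exponentially. By (Q1), $\Gamma_p$ is asymptotic to an orbit $\Gamma_p^\infty$ with $y_2=0$, continuous in $p$. By (Q2), the remaining change of $I$ is small.
\end{proof}

We now select an interval $\mathcal I^\pm$ of parameters $p$ on each side. On side $-$, choose $\mathcal I^-$ so that $\Gamma_p^\infty$ has $I\approx0.42E_*$ at one endpoint and $I\approx0.58E_*$ at the other.

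On side $+$, we must also consider the linear equation of the next auxiliary oscillator along $\Gamma_p$. Let $M$ be its elliptic monodromy on $\cO_{2N}$. Every solution is asymptotic, $J$ periods before node $0$, to $M^{-J}\mathsf v$ for a unique vector $\mathsf v$. If $0.4E_*\le I\le0.6E_*$ on $\Gamma_p^\infty$, the equation has an exponential dichotomy in the future, by Lemma \ref{LEM:pair}. The vectors $\mathsf v$ that give decaying solutions form a line $\mathcal B(p)$, continuous in $p$. Since $M$ has no invariant line, it turns every line by at least $4\eta_0$ for some $\eta_0>0$.

The curve $p\mapsto\Gamma_p^\infty$ meets each of the uncountably many tori in (Q2). We can therefore choose $\mathcal I^+$ with these three properties:
\begin{itemize}
\item its endpoints give two such tori, with different frequency ratios;
\item $0.44E_*<I<0.56E_*$ on $\Gamma_p^\infty$ for all $p\in\mathcal I^+$;
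\item $\mathcal B(p)$ varies by less than $\eta_0$ on $\mathcal I^+$.
\end{itemize}

Finally, consider the same oscillator along the horseshoe orbit $(\sh\sa^N)^\infty(\sh\sa^{2N})^\infty$. Its solution which decays in the past is asymptotic to $M^J\mathsf v_0$ after $J$ periods of $\cO_{2N}$, for some $\mathsf v_0\neq0$. We choose $J_n\in\{\lfloor e^{L_n}\rfloor,\lfloor e^{L_n}\rfloor+1\}$ so that
\begin{equation}\label{angle}
\angle\big(M^{J_n}\mathsf v_0,\mathcal B(p)\big)\ge\eta_0\qquad\text{for all }p\in\mathcal I^+.
\end{equation}

\section{Construction of the cascade}\label{SEC:4}

We now prove Proposition \ref{PROP}. When discussing stage $n$, we write $L=L_n$ and measure durations in the own time of generation $n$. The main oscillator of generation $n-1$ is called \emph{old}, and the oscillators of generation $n+1$ are called \emph{new}.

\subsection{The itinerary}
Read the word of side $-$ in forward time, so that its amplifying part becomes a damping word. Generation $n$ will follow the concatenation of seven parts:
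\begin{itemize}
\item[I.] $\sa^{\lfloor\sqrt L\rfloor}$;
\item[II.] the finite part of the word of side $-$, which ends at its node $0$, at a time $t_n^-$;
\item[III.] the damping word, until its linear solution has decreased by the factor $e^{-20L}$;
\item[IV.] $(\sh\sa^N)^{\lfloor e^L\rfloor}$;
\item[V.] $(\sh\sa^{2N})^{J_n}$, which ends at a time $t_n^+$;
\item[VI.] the finite part of the word of side $+$, which starts at its node $0$;
\item[VII.] $\sa^{2N_n}$, where $N_n=\lfloor C_1L\rfloor$.
\end{itemize}
Here $C_1$ is a large constant independent of $\lambda$. Part III has duration at most $CL/\lambda$. Stage $n$ begins at the first node and ends near the middle of part VII. The later nodes serve only to impose a boundary condition. For $n=n_0$, we omit parts I--III and start with $s=0$.

\subsection{The fixed point problem}
The unknowns are the following.
\begin{itemize}
\item Functions $0\le\rho_{n,j}\le4\eps$, with the weak-$*$ topology. They stand for $y_{n,j}^2$.
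\item Values $(s_a,\bar v_a,E_a)$ and a flight time for each node, in the ranges of the horseshoe.
\item The duration from $t_n^+$ to $t_{n+1}^*$, in $[\pi N_n,3\pi N_n]$. Together with the flight times and $t_n^*\to0$, this determines all times.
\item Parameters $p_n^\pm\in\mathcal I^\pm$, and the energy $\mathsf E_n$ at the first node of part IV, with $|\mathsf E_n-E_*|\le e^{-6L_n}$.
\end{itemize}
They form a compact, convex, metrizable set $\mathcal X$. Given $Z\in\cZ$, we update them by the following rules. Each scalar update is followed by the projection onto its allowed interval.

\smallskip\noindent
\textbf{Rule 1.} Put $v_a=\mathsf g(s_a,\bar v_a,E_a)$, with $v=0$ at the last node. Starting from $(s_a,v_a,E_a)$, solve the equation of the pair, with the external potential given by $e(Z)$ and by the functions $\rho$ of the other generations. This potential is $O(\lambda)$. Let $(s',v',E')$ be the point of return. Update the flight time, and set
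\[
s_{a+1}\leftarrow s',\qquad \bar v_a\leftarrow\bar v_a+v_{a+1}-v'.
\]
These two values lie in the interior of their ranges. From part IV on, set $E_{a+1}\leftarrow E'$. Before part IV, set $E_a\leftarrow E_a+E_{a+1}-E'$. Joining the pieces in phase space by a partition of unity defines $y_n$ on stage $n$.

\smallskip\noindent
\textbf{Rule 2.} Outside its own stage, each oscillator solves the linear equation obtained from \eqref{chain} by replacing every $y^2$ by $\rho$. We select the solutions as follows, using nodes a fixed large distance inside the indicated parts.
\begin{itemize}
\item The new main oscillator lies in the unstable direction of $\cO_{2N}$ near the start of part V, and has energy $p_n^+$ at $t_n^+$.
\item The old oscillator lies in the direction of the decaying solution near the end of part III, and has energy $p_n^-$ at $t_n^-$.
\item The new auxiliary oscillator lies in the unstable direction of $\cO_N$ near the start of part IV. It is normalized so that its $v$-coordinate at $t_{n+1}^*$ equals the value $v_0$ at the first node of stage $n+1$. (In this normalization, replace $1/x$ by $x/\max(x^2,1)$, where $x$ is the $v$-coordinate of the solution that starts from a unit vector.) Its $s$-coordinate, projected onto $[-|v_0|,|v_0|]$, is the updated $s_0$ of stage $n+1$.
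\item After its own stage, an auxiliary oscillator is continued from its final value.
\end{itemize}
Use continuous lifts of the arguments of the main oscillators, with $2\pi\Z$ corresponding to the section. Let $\Theta_n\in2\pi\Z$ be nearest to the total rotation of the unstable solution along the exact orbit $\cO_{2N}$ over the same periods of part V. We update $t_{n+1}^*$ to be the time at which the argument of the new main oscillator equals $\Theta_n+2\pi N_n$.

\smallskip\noindent
\textbf{Rule 3.} Replace $\rho_{n,j}$ by the minimum of $y_{n,j}^2$, $4\eps$, and the following envelopes:
\begin{itemize}
\item $e^{-n}$ before stage $n-1$;
\item $e^{-20L}+C_2p_0e^{-c_2|t-t_n^\pm|}$ for the new main oscillator before $t_n^+$, and for the old oscillator between $t_n^-$ and the end of part III;
\item $e^{-20L}+e^{-c_3\sqrt L}e^{-c_3|t-t_{n+1}^*|}$ for the new auxiliary oscillator during stage $n$;
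\item $e^{-20L_n}$ for $y_{n,1}$ after part III of stage $n+1$, and for $y_{n,2}$ after stage $n$.
\end{itemize}
The constant $c_3$ is small and independent of $\lambda$. The constants $c_2,C_2$ are determined by the amplifying words, and $p_0$ is small in terms of them.

\smallskip\noindent
\textbf{Rule 4.} At $t_{n+1}^*$, stages $n$ and $n+1$ each give a state of the two pairs $n$ and $n+1$. We record three mismatches: in the total energy of these pairs, in the energy of $y_{n,1}$, and in the lifted argument of $y_{n,1}$ minus a multiple $2\pi d_n$, with $d_n\in\Z$ chosen in Step 5 below. We add these mismatches to $\mathsf E_n$, $p_{n+1}^-$, and $p_n^+$, respectively, with signs also chosen in Step 5.

\smallskip
These rules define a continuous map $\mathcal T:\mathcal X\times\cZ\to\mathcal X$.

\begin{lemma}\label{LEM:fix}
If $n_0$ is large, every solution of $\mathcal T(X,Z)=X$ gives a cascade for $e(Z)$.
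\end{lemma}

\begin{proof}
All estimates are uniform in $(X,Z)$, and $o(1)$ refers to $n\to\infty$.

\smallskip\noindent
\textbf{Step 1: parts III--V.} By the envelopes, the external potential on pair $n$ is $O(e^{-20L})$, apart from terms of size $O(p_0)$ which decay exponentially away from $t_n^\pm$. These parts last $O(e^L)$, so no projection acts on their node energies. By \eqref{cross}, the nodes differ from those of the corresponding reference orbit of energy $E_*$ by at most
\begin{equation}\label{close}
C\big(e^{-6L}+e^{-c\,\mathsf d}\big).
\end{equation}
Here $\mathsf d$ is the number of nodes to the nearest end of the part.

The sum of these errors is bounded, and it is small away from the ends. Hence the three solutions selected in Rule 2 stay in their unstable cones (in backward time, for the old oscillator). They grow like the reference solutions, up to bounded factors. In particular, the two main oscillators obey their envelopes in parts V and III. At $t_n^\pm$, their lifted arguments are within $O(1)$ of numbers that do not depend on $(X,Z)$. On side $+$, that number is $\Theta_n$.

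\smallskip\noindent
\textbf{Step 2: parts II and VI.} Take any sequence of fixed points with $n\to\infty$ and $p_n^+\to p$, and translate $t_n^+$ to zero. A subsequence converges on bounded time intervals. Until $I$ reaches $0.65E_*$, the limit solves \eqref{model} and follows the word of Proposition \ref{PROP:tr}. It has $I=p$ at node $0$, and $I$ is small in the past.

By \eqref{loc2}, as in the proof of that proposition, $I$ stays close to its value on $\Gamma_p$. It therefore never reaches $0.65E_*$, and by uniqueness the limit is $\Gamma_p$. The same argument applies on side $-$. Thus, on bounded intervals around $t_n^\pm$, the trajectory is within $o(1)$ of $\Gamma_{p_n^\pm}$.

\smallskip\noindent
\textbf{Step 3: parts I and VII.} The set $y_2=\dot y_2=0$ is invariant under every external potential. So the steps labelled $\sa$ satisfy
\[
\max(|s_{a+1}|,|v_a|)\le\theta\max(|s_a|,|v_{a+1}|).
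\]
We have $v=0$ at the last node and $|s_0|\le|v_0|$ at the first. It follows that $y_{n,2}$ decays geometrically along part VII, and also backward along part I.

By (Q1), Step 2, and the envelopes, the two main oscillators stay within $o(1)$ of an exact orbit of the subsystem $y_2=0$, from a large fixed time after $t_n^+$ until $t_{n+1}^*$. Here we take $\lambda$ so small that $\eta\ll c_3$ and $\eta C_1\ll1$. This exact orbit starts arbitrarily close to $\Gamma_{p_n^+}^\infty$. The same holds in part I. By (Q2), no projection acts on the energies during stage $n$, or on its duration.

By \eqref{close}, the direction of the new auxiliary oscillator at the end of part V is described, up to $o(1)$, by the vector $M^{J_n}\mathsf v_0$. By \eqref{angle} and Step 2, this oscillator enters its unstable cone within a bounded time after $t_n^+$. It then grows exponentially until $t_{n+1}^*$. Hence neither the regularization nor the projection in Rule 2 is active. Its final size is $O(\theta^{\sqrt L})$. For small $c_3$ and large $C_1$, it obeys its envelope in parts IV--VII.

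\smallskip\noindent
\textbf{Step 4: propagators.} Consider \eqref{hill} for generation $n+i$ during stage $n$, with $|i|\ge2$. The effect of the active oscillators on the norm $|\cdot|_l$ has rate at most $C\lambda K^{-|i|}/l$. The other oscillators and the errors have negligible total effect, by the envelopes and because $h_n$ is exponentially small. Parts other than IV and V thus contribute a factor at most $\exp(CLK^{-|i|})$.

In parts IV and V, the same rate bound suffices if $|i|\ge CL$ or $lK^i\ge e^{2L}$. Otherwise, we use it only for the first and last $CL$ nodes. In between, Lemma \ref{LEM:per}\,(ii) and \eqref{close} apply, and the accumulated error is $O(e^{2L}e^Le^{-6L})$.

For $|i|\le1$, the parts other than IV and V last $O(L)$ and contribute $e^{CL}$. In parts IV and V, we argue as before, using Lemma \ref{LEM:per}\,(i) in the resonant cases. The only remaining case is $i=0$, $l=1$. There the equation has the solution $y_{n,j}$, whose norm is bounded above and below. Conservation of the Wronskian then bounds the propagator by $Ce^L$.

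Multiplying over all stages proves the propagator bound in (C2). The function $\varrho_{n+1,j}$ grows at the Floquet rate during the resonant part of stage $n$, is constant before that part, and equals $1$ after it. The bound for $y_{n,j}$ in (C2) follows, as do the envelopes before amplification. For $n=n_0$, we take $\varrho=1$.

It remains to check the last envelope. At the end of part III of stage $n+1$, we have $|y_{n,1}|_1\lesssim e^{-20L}$. Its later growth is bounded as follows.
\begin{itemize}
\item Parts IV and V of all later stages contribute a bounded factor. Indeed, its frequency is bounded, so the errors \eqref{close} are summable, and they carry the weight $K^{-|i|}$.
\item Parts III contribute at most $Ce^{L/5}$, by \eqref{select}.
\item All other parts contribute at most $C\exp(C\lambda C_1L)$.
\end{itemize}
The total is at most $e^L$ for small $\lambda$, and the envelope holds. Finally, $|y_{n,2}|_1\lesssim\theta^{N_n/3}$ at $t_{n+1}^*$. The rate bound and Lemma \ref{LEM:per} limit its later growth to $e^{C_3L}$, where $C_3$ is independent of $\lambda$ and $C_1$ when $\lambda C_1\le1$. We take $C_1$ large in terms of $C_3$.

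Thus $\rho_{n,j}=y_{n,j}^2$ everywhere, and (C1) holds.

\smallskip\noindent
\textbf{Step 5: matching.} We show that each mismatch has opposite signs at the two endpoints of the corresponding parameter interval.

The total energy of pairs $n$ and $n+1$ is conserved, up to $O(e^{-8L})$, from the start of part IV of stage $n$ to $t_{n+1}^*$. The same is true from $t_{n+1}^*$ to the start of part IV of stage $n+1$. The first mismatch is therefore $\mathsf E_n-\mathsf E_{n+1}+O(e^{-8L})$. It has the required signs because $e^{-6L_n}-e^{-6L_{n+1}}\gg e^{-8L_n}$.

By Step 3, the energy of $y_{n,1}$ at the end of stage $n$ lies in $(0.43E_*,0.57E_*)$. At the start of stage $n+1$, it is close to $0.42E_*$ or $0.58E_*$ when $p_{n+1}^-$ is an endpoint of $\mathcal I^-$. This treats the second mismatch.

If $p_n^+$ is an endpoint of $\mathcal I^+$, then by Step 3 and (Q2) the trajectory stays near the corresponding torus in part VII. Let $\mathfrak r$ be its frequency ratio. Between $t_n^+$ and $t_{n+1}^*$, the argument of $y_{n,1}$ increases by $2\pi N_n(\mathfrak r+o(1))$. The lifted argument supplied by stage $n+1$ is a fixed number plus $O(\sqrt L)$. The two values of $\mathfrak r$ differ, so a suitable $d_n$ gives the third mismatch opposite signs at the endpoints.

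Choose the signs in Rule 4 so that the updates point inward at the endpoints. At a fixed point, all three parameters are then interior, and the mismatches vanish. Hence $y_{n,1}$ is $C^1$ across $t_{n+1}^*$. The two auxiliary oscillators are $C^1$ by construction. The oscillator $y_{n+1,1}$ lies on the section from both sides, and its velocity is determined by the total energy. We have obtained a solution of \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP}]
On the closed set $\{\mathcal T(X,Z)=X\}$, Lemma \ref{LEM:fix} makes $\mathcal F$ a continuous map into $\cZ$. By Dugundji's theorem \cite{D51}, it extends to a continuous map $\mathcal X\times\cZ\to\cZ$. The Schauder--Tychonoff theorem gives a fixed point of $(\mathcal T,\mathcal F)$.
\end{proof}

\section{Finite-time blow-up for HNLW}\label{SEC:5}

\subsection{The ansatz}
For a ring $i=(n,j)$, write
\[
m=K^n,\qquad R=R_n,\qquad \ell=(R/m)^{1/2},\qquad h=h_n=\ell/R=(m\ell)^{-1}.
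\]
The assumption $\gamma>4$ is what makes $h$ exponentially small in $n$. We call $t_n^\circ$ the \emph{birth time} of the ring. Note that $|t_n^\circ|\ll\ell$.

Fix a real, nonzero $\varphi\in C_c^\infty(\R^2)$, supported in the unit disc, with $|\widehat\varphi(\xi)|\lesssim e^{-|\xi|^{2/3}}$. Let $\Phi_i$ be $\varphi((P-P_i)/\ell)\cos(k_jmz)$, normalized in $L^2(dr\,dz)$. Let $\chi_i$ be a cutoff of the same Gevrey class, equal to $1$ for $|P-P_i|\le2\ell$ and supported in $|P-P_i|\le3\ell$.

After birth, we represent the wave on ring $i$ as
\begin{equation}\label{ansatz}
u_i=m^{-1}\big(g_0|S^{d-2}|r^{d-2}\big)^{-1/2}f_i,\qquad f_i=y_i\Phi_i+w_i .
\end{equation}
For an axisymmetric potential $W$, the equation $(\partial_t^2-\Delta+W)u_i=0$ becomes
\[
\big(\partial_t^2-\partial_r^2-\partial_z^2+c_d'r^{-2}+W\big)f_i=0.
\]
For $\xi\in\R^2$, let $\mathsf d_1(\xi)$ and $\mathsf d_0(\xi)$ be the square roots of $\ell$ times the distance from $\xi$ to the odd and even multiples of $(0,k_jm)$, respectively. With $\beta(t)=1+t/t_n^\circ\in[1,2]$, put
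\[
\|f\|_t=\|e^{\beta(t)\mathsf d_1}\widehat f\|_{L^2},\qquad \|V\|_{\mathbb A_t}=\|e^{\beta(t)\mathsf d_0}\widehat V\|_{L^1}.
\]
By subadditivity, $\mathbb A_t$ is an algebra, and
\begin{equation}\label{alg}
\|Vf\|_t\lesssim\|V\|_{\mathbb A_t}\|f\|_t,\qquad
\big\|e^{\beta(t)\mathsf d_0}\widehat{Vf^2}\big\|_{L^\infty}\lesssim\|V\|_{\mathbb A_t}\|f\|_t^2 .
\end{equation}
We also have $\|\Phi_i\|_t+\|\chi_i\|_{\mathbb A_t}\lesssim1$.

Let $\cZ$ be the set of families $(e_i,w_i,u_i^-)$ with the following properties.
\begin{itemize}
\item $|e_i|\le h^{1/3}$.
\item For $t\ge t_n^\circ$, the function $w_i$ is supported in $|P-P_i|\le2\ell$, and
\[
\|w_i\|_t+m^{-1}\|\nabla_{t,r,z}w_i\|_t\le h^{1/2}.
\]
\item For $t\le t_n^\circ$, the function $u_i^-$ is axisymmetric, is supported within distance $\ell+|t|$ of ring $i$, and satisfies
\[
\|u_i^-\|_{H^d(\R^d)}+\|\partial_tu_i^-\|_{L^2(\R^d)}\le e^{-n^2}.
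\]
\end{itemize}
All times lie in $[t_{n_0}^\circ,0]$. We use the weak-$*$ topology for $e_i$ and the $C_tL^2$ topology for the other components. Then $\cZ$ is compact, convex, and metrizable.

Given $Z\in\cZ$ and a cascade $y$, let $u_i=u_i^-$ before birth, and define $u_i$ by \eqref{ansatz} after birth. Put
\[
u=\sum_iu_i,\qquad W=|\cdot|^{-\gamma}*u^2.
\]
After the birth of ring $i$, its support is at distance $\gtrsim R$ from all the other supports. We define $\mathcal F(Z,y)=(\tilde e_i,\tilde w_i,\tilde u_i^-)$ as follows.
\begin{itemize}
\item $\tilde e_i=m^{-2}W(t,P_i)-\sum_{i'}\Lambda^i_{i'}y_{i'}^2$.
\item The function $\tilde f_i=y_i\Phi_i+\tilde w_i$ solves
\begin{equation}\label{cell}
\big(\partial_t^2-\partial_r^2-\partial_z^2+m^2Q_i+V_i\big)\tilde f_i=0,\qquad V_i=\chi_i\big(c_d'r^{-2}+W-W(t,P_i)\big),
\end{equation}
with $\tilde w_i=\partial_t\tilde w_i=0$ at birth.
\item The function $\tilde u_i^-$ solves $(\partial_t^2-\Delta+W)\tilde u_i^-=0$ backward in time, from the data \eqref{ansatz} at birth with $w_i=0$.
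\end{itemize}
If $t_n^\circ<t_{n_0}^*$, we start \eqref{cell} at $t_{n_0}^*$ and put $\tilde u_i^-=0$. All outputs are extended by constants to times before $t_{n_0}^*$.

\subsection{Estimates after birth}

\begin{lemma}\label{LEM:pot}
For $t\ge t_n^\circ$, we have $\|V_i\|_{\mathbb A_t}\lesssim m^2h$ and $|\tilde e_i|\lesssim h^{1/2}$.
\end{lemma}

\begin{proof}
The potential generated by all other rings is analytic in a complex ball of radius $cR$ about $P_i$. There it is bounded by
\[
C\sum_{n'}K^{-2n'}\max(R_n,R_{n'})^{-\gamma}\lesssim m^2.
\]
A cutoff at scale $\ell$ times a coordinate of $P-P_i$ has $\mathbb A_t$-norm $O(\ell)$. Taylor expansion therefore bounds the contribution of this potential to $V_i$ by $Cm^2\ell/R$. The term $r^{-2}$ is smaller still.

The potential of ring $i$ itself is $m^2g_0^{-1}\int\cG(P/R,P'/R)f_i^2(P')\,dP'$. Rescale so that $R=1$ and $\ell=h$. In \eqref{ker}, substitute $a=2\sqrt{rr'}\sin(\vartheta/2)$. Near $P_i$, this gives
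\begin{equation}\label{split}
\cG(P,P')=\int_0^1\big(|P-P'|^2+a^2\big)^{-\gamma/2}a^{d-3}B(r,r',a)\,da+\text{an analytic function},
\end{equation}
where $B$ is analytic in $(r,r')$, uniformly in $a$. The analytic term is treated as above.

In the integral, expand $B$ in a Taylor series in $(r,r')$. The planar Fourier transform of $(|P|^2+a^2)^{-\gamma/2}$ has norm $O(a^{-\gamma-1})$ in $L^1(\langle\xi\rangle d\xi)$. This is integrable against $a^{d-3}da$, because $\gamma<d-3$. Moreover,
\[
\big\|\chi_i(e^{i\xi\cdot(P-P_i)}-1)\big\|_{\mathbb A_t}\lesssim\min(1,\ell|\xi|)\,e^{\beta(t)\mathsf d_0(\xi)}.
\]
Together with \eqref{alg}, this proves the first estimate.

For a ring that has been born, $\int f_{i'}^2=y_{i'}^2+O(h_{n'}^{1/2})$. Since $\cG$ is $C^1$, we get
\[
|\tilde e_i|\lesssim\sum_{n'}K^{-2|n-n'|}h_{n'}^{1/2}\lesssim h_n^{1/2}.
\]
The unborn rings contribute less.
\end{proof}

\begin{lemma}\label{LEM:w}
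The function $\tilde w_i$ satisfies the conditions in the definition of $\cZ$.
\end{lemma}

\begin{proof}
The support condition follows from finite speed of propagation. Let $U_\xi$ be the propagator of $\ddot y+(|\xi|^2+m^2Q_i)y=0$, in the norm $\langle\xi/m\rangle|y|+|\dot y|/m$. Let $\mathsf b=\mathsf d_1(\xi)^2/\ell$ be the distance from $\xi$ to the odd lattice, and write $B_n=e^{CL_n}$.

If $\mathsf b\le m/2$, compare with the nearest harmonic, using (C2) and Gronwall's inequality. Otherwise, use the bound $Ce^{Cm(t-t')}$. In both cases,
\[
\|U_\xi(t,t')\|\lesssim B_n\frac{\varrho_i(t)}{\varrho_i(t')}\exp\big(CB_n\min(\mathsf b,m)(t-t')\big).
\]
We have $\min(\mathsf b,m)\le mh^{1/2}\mathsf d_1$ and $CB_nmh^{1/2}\le1/|t_n^\circ|$. Thus the exponential is absorbed by the decrease of $\beta(t)$.

The source in the equation for $\tilde w_i$ is
\[
-V_i(\tilde w_i+y_i\Phi_i)+y_i(\partial_r^2+\partial_z^2+k_j^2m^2)\Phi_i.
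\]
By Lemma \ref{LEM:pot}, its norm is $O(m^2h(\|\tilde w_i\|_t+|y_i|))$. Let $X(t)$ be the norm of $\tilde w_i$ in the definition of $\cZ$, divided by $\varrho_i(t)$. Duhamel's formula gives
\[
X(t)\lesssim B_nmh\int_{t_n^\circ}^t\big(X(t')+B_n\big)\,dt'.
\]
Hence $X\lesssim B_n^2e^{n^{3/4}}h\ll h^{1/2}$.
\end{proof}

\subsection{Estimates before birth}

\begin{lemma}\label{LEM:pre}
The function $\tilde u_i^-$ satisfies the conditions in the definition of $\cZ$. At a fixed point of $\mathcal F$, for every $s$ we have
\begin{equation}\label{small}
\sup_{t\le t_n^\circ}\|(u_i^-,\partial_tu_i^-)(t)\|_{\mathcal H^s}\le C_sK^{C_sn}\exp(-ce^{L_n}).
\end{equation}
\end{lemma}

\begin{proof}
The support condition again follows from finite speed of propagation. Generation $n$ is born during a stage with index at most $n-cn^{3/4}$. By (C2), its data at birth obey the bound in \eqref{small}.

During stage $n'$, only generations up to $n'+Cn'^{3/4}$ have been born. By (C2) and the definition of $\cZ$, those beyond $n'+1$ generate a potential much smaller than $K^{2n'}$. The unborn ones generate a bounded potential. Hence $\|W\|_{L^\infty}\lesssim K^{2n'}$ during stage $n'$.

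On that stage, apply the energy estimate to $\|\nabla_{t,x}\tilde u_i^-\|_{L^2}+K^{n'}\|\tilde u_i^-\|_{L^2}$. The total growth in backward time is at most
\[
\exp\Big(C\sum_{n'\le n-cn^{3/4}}e^{L_{n'}}\Big)\le\exp\big(Cn\,e^{L_n-cn^{1/4}}\big)=\exp\big(o(e^{L_n})\big).
\]
This proves the bound for $s=1$.

The potential of the born rings is smooth on the supports of the unborn ones, with derivatives of order $s$ bounded by $C_sK^{C_sn}$. For the remaining potential we use
\[
\|(|\cdot|^{-\gamma}*f^2)g\|_{H^s}\lesssim_s\|f\|_{H^{\max(s,d)}}^2\|g\|_{H^s}.
\]
Duhamel's formula for the free wave equation now gains one derivative at a time, at the cost of a factor $C_sK^{C_sn}$. This gives the bound for $s\le d+1$, and so the first assertion. At a fixed point, the improved bound can be fed back into the potential, and the induction continues for all $s$.
\end{proof}

\subsection{Proof of Theorem \ref{THM}}
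By Lemmas \ref{LEM:pot}--\ref{LEM:pre}, the map $\mathcal F$ takes values in $\cZ$ for large $n_0$. It is continuous, by the compactness of $\cZ$ and uniqueness for the linear equations that define it. Proposition \ref{PROP} gives a fixed point.

At this point $m^2Q_i=W(t,P_i)$, so each $u_i$ solves $(\partial_t^2-\Delta+W)u_i=0$ on all of $[t_{n_0}^*,0)$. Therefore $u=\sum_iu_i$ solves \eqref{HNLW}.

At time $t_{n_0}^*$, finitely many rings have been born, and they have smooth data. The sum of the others is smooth by \eqref{small}. All supports lie in a bounded set. Hence the data belong to $C_c^\infty$.

The solution is smooth for $t<0$. Indeed, on a compact time interval only finitely many rings have been born. For these, \eqref{split} bounds the local $C^s$ norm of the self-potential by $C\|f_i\|_{H^s}^2$, so the wave equation gains derivatives indefinitely.

By (C1) and Lemma \ref{LEM:w}, during stage $n$ the two rings of generation $n$ carry an amount at least $c$ of $\int|\nabla_{t,x}u|^2dx$. The measure of their supports tends to zero. H\"older's inequality and the Sobolev embedding give \eqref{blow}. We also see that $E[u]\ge c$, uniformly in $n_0$.

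Finally, fix $r>0$. For $t$ close to $0$, the region $|x|>r$ meets only finitely many generations, and each of them satisfies $t\ge t_{n+2}^*$. Also $W\lesssim K^{2n}$ on generation $n$. By (C1), their total energy is at most
\[
C\sum_{n\ge n_0}\big(e^{-2L_n}+h_n\big),
\]
which is less than $\kappa E[u]$ for large $n_0$. This proves \eqref{conc}. Translating time by $T=|t_{n_0}^*|$ completes the proof. \qed

\end{document}
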